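\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\def\proof{\par\medskip\noindent{\it Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\fk{\mathfrak k}
\def\ft{\mathfrak t}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fz{\mathfrak z}
\def\cB{{\cal B}}
\def\cT{{\cal T}}
\def\cI{{\cal I}}
\def\eps{\epsilon}
\def\ga{\gamma}
\def\al{\alpha}
\def\si{\sigma}
\def\Hom{\mbox{\rm Hom}}

\begin{document}
\title{Bending Hamiltonians, handlebodies and non-ergodic pseudo-Anosov maps of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The Dehn twists along the meridians of a handlebody have a common fixed set in the character variety of its boundary. Linearizing them along this set gives a Lie algebra of bending Hamiltonians on a space of polygons. We use this algebra to construct, for every closed surface of genus $g\ge 2$ and every compact connected semisimple Lie group $K$, pseudo-Anosov mapping classes which are not ergodic on the $K$-character variety. They preserve families of tori of positive measure. The existence of non-ergodic pseudo-Anosov maps is a problem of Goldman, whose answer for closed surfaces was known only for $g=2$ and $K=SU(2)$.
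\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, with fundamental group $\pi$ and mapping class group $\Gamma$. Let $K\ne 1$ be a compact connected semisimple Lie group. We denote by $X$ the component of the trivial representation in $\Hom(\pi,K)/K$. It is the whole space if $K$ is simply connected. The group $\Gamma$ preserves the symplectic form of $X$, see \cite{Go1}. In \cite{Go3} and \cite{PX} it was proved that $\Gamma$ is ergodic for the Liouville measure. The same is true of the Torelli group \cite{Bo} and, for $K=SU(2)$, of the Johnson kernel \cite{FM}.

A single hyperbolic element of $SL_2(\Z)$ is already ergodic on the torus, so one may ask whether a single pseudo-Anosov map is ergodic on $X$. In \cite[\S 2]{Go4} Goldman posed the problem of finding a pseudo-Anosov map of a closed surface which is not ergodic on the $SU(2)$-character variety. Saadi \cite{Sa} did this in genus two. Here we solve the problem in every genus and for every $K$.

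Our starting point is an idea of Kapovich and Millson \cite{KM2}. The bending Hamiltonians of polygons in Euclidean 3-space have common critical points, the degenerate polygons. At such a point all the bending fields can be linearized at once, and this leads to the Gassner representation. We linearize a different family of Hamiltonians along a common critical set. Let $V$ be a handlebody with boundary $\Sigma$. A {\em meridian} is an essential simple closed curve on $\Sigma$ which bounds a disk in $V$. Let $L\subset X$ be the set of representations which extend to $\pi_1(V)$. Near $L$ the Dehn twist $T_\ga$ along a meridian $\ga$ is the time one map of a function which is critical along $L$. The normal cone of $L$ is a space of $2g$-gons in the Lie algebra of $K$, and the Hessians of these functions are bending Hamiltonians. Long products of twists approximate the flows of the Lie algebra $\cB$ which the Hessians generate. It remains to find an integrable system in $\cB$ and to apply the KAM theorem.

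A {\em KAM set} of $\phi\in\Gamma$ will mean a compact $\phi$-invariant subset of $X$ of positive measure which is a union of Lagrangian tori. We require each torus to be preserved by a power of $\phi$ which acts on it as a translation. Our KAM sets lie in small neighborhoods of $L$, so their complements also have positive measure. Hence $\phi$ is not ergodic.

For $SU(2)$ we obtain an explicit condition on exponents.

\medskip
{\bf Theorem A.} {\em Let $K=SU(2)$. Let $\ga_1,...,\ga_s$ be meridians, the first $3g-3$ of which form a pants decomposition. There is $\eta>0$ with the following property. Let $\phi$ be any word in the twists $T_{\ga_i}^{\pm1}$, and let $n_i$ be the exponent sum of $T_{\ga_i}$ in $\phi$. Suppose that for some $n>0$
$$
|n_i-n|\le \eta n \quad (i\le 3g-3),\qquad |n_i|\le\eta n\quad (i>3g-3).
$$
Then every neighborhood of $L$ contains a KAM set of $\phi$. In particular $\phi$ is not ergodic on $X$.}

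\medskip
{\bf Corollary.} {\em Let $K=SU(2)$, and let $T_P$ be the product of the twists along a pants decomposition $P$ consisting of meridians.

(i) There are meridians $\ga$ such that $P\cup\ga$ fills $\Sigma$. For each of them and all large $n$, the class $T_P^nT_\ga^{-1}$ is pseudo-Anosov and is not ergodic on $X$.

(ii) There is a finitely supported random walk on a non-elementary subgroup of $\Gamma$ whose $n$-th step is a non-ergodic pseudo-Anosov map with probability tending to $1$.}

\medskip
In higher rank the twists along a pants decomposition no longer form a completely integrable system, and we use all of $\cB$. Let $\cI(k)$ be the $k$-th term of the Johnson filtration of $\Gamma$, so that $\cI(1)$ is the Torelli group.

\medskip
{\bf Theorem B.} {\em Let $g\ge2$ and let $K$ be any nontrivial compact connected semisimple Lie group. Let $\Gamma'\subset\Gamma$ be a subgroup of finite index, let $k\ge1$, and let $O$ be a neighborhood of $L$. Then $\Gamma'\cap\cI(k)$ contains a pseudo-Anosov map which has a KAM set in $O$ and is not ergodic on $X$.}

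\medskip
Applying Theorem B to a product of groups and projecting to the factors, we also obtain pseudo-Anosov maps which are non-ergodic for any finite list of groups $K$ at once. We do not treat the components of $\Hom(\pi,K)/K$ which correspond to nontrivial bundles. Nor do we decide whether some pseudo-Anosov map is ergodic on $X$.

We now compare our results with earlier ones; see \cite{CMS} for a recent survey. KAM theory was brought to this problem by Brown \cite{Br}, for the one-holed torus and $SU(2)$. Forni, Goldman, Lawton and Matheus \cite{FGLM} treat the same surface for $SU(2)$ and $SU(3)$. These papers study an elliptic fixed point of a given map, for suitable boundary conditions. A closed surface has no boundary condition to vary, and for us the small parameter is the distance to $L$. Saadi's examples are of another kind: they lie in a group generated by two multitwists which preserves a rational function. We know of no earlier example on a closed surface of genus at least three, or on a closed surface for a simple group of higher rank.

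The bending Hamiltonians come from \cite{KM1} and \cite{Kl}. The integrable system in \S4 is a limit of the one studied by Jeffrey and Weitsman \cite{JW}. Recovering flows from diffeomorphisms close to the identity is an idea familiar from \cite{Gh} and \cite{LR}. The last step of \S6 is a simple case of the theory of transitive Lie algebras, see \cite{SS}.

\section{The polygon space of a handlebody.}

Choose standard generators
$$
\pi=\langle a_1,b_1,...,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]\rangle
$$
such that the $a_i$ are meridians and the $b_i$ map to a basis of the free group $F=\pi_1(V)$. Let $\fk$ be the Lie algebra of $K$, with an invariant inner product. We write $b\cdot p$ for the adjoint action. When a representation is understood we use the same letter for an element of $F$ and for its image in $K$.

We need the extended moduli space of \cite{Hu} and \cite{Je}. This is an invariant neighborhood ${\cal N}$ of $\Hom(\pi,K)$ in $K^{2g}$, with a symplectic form. The action of $K$ by conjugation is Hamiltonian, and its moment map is a constant multiple of $\log\prod[a_i,b_i]$. At a point of $\Hom(\pi,K)$ the form restricts to the cup product on $Z^1(\pi,\fk)$. Thus reduction at zero gives the usual symplectic form on the character variety.

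Let $\tilde L=\Hom(F,K)\cong K^g$ be the submanifold $a_1=\dots=a_g=1$ of ${\cal N}$. It has half the dimension of ${\cal N}$, and it is isotropic because $H^2(F,\R)=0$. By the equivariant Weinstein theorem, a neighborhood of $\tilde L$ in ${\cal N}$ is isomorphic to a neighborhood of the zero section in $T^*\tilde L$. We fix such an isomorphism. It matches the moment maps, since both vanish on $\tilde L$.

Its derivative identifies $T^*\tilde L$ with the normal bundle $K^g\times\fk^g$ of $\tilde L$. Here the coordinate $p_i\in\fk$ is the first order variation of $a_i$. The moment map of $T^*\tilde L$ is linear on the fibers, so it is the normal derivative of the moment map of ${\cal N}$. Its zero level is therefore
$$
\tilde M=\Big\{(b,p)\in K^g\times\fk^g:\ \sum_{i=1}^g (p_i-b_i\cdot p_i)=0\Big\}.
$$
A point of $\tilde M$ gives a closed $2g$-gon in $\fk$ with edges $p_i$ and $-b_i\cdot p_i$.

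Let $M$ be the quotient by $K$ of the set of points of $\tilde M$ whose stabilizer is the center. It is a symplectic manifold of dimension $2d$, where $d=(g-1)\dim K$. We have identified a neighborhood of $L$ in $X$ with a neighborhood of the zero section in $\tilde M/K$, and the identification is symplectic on $M$.

Let $L^*\subset L$ be the set of representations whose centralizer is the center. The part of $M$ over $L^*$ is the real analytic symplectic manifold $T^*L^*$. Its fiber over $\si$ is $H^1(\pi,\fk)/H^1(F,\fk)$, and the class of a cocycle $c$ has coordinates $p_i=c(a_i)$.

Suppose that $\ga\in\pi$ maps to $1$ in $F$. Let $e_\ga:\tilde M\to\fk$ be the normal derivative of $\rho\mapsto\log\rho(\ga)$. Over $L^*$ this is just $e_\ga=c(\ga)$. We have
\begin{equation}\label{e}
e_{a_i}=p_i,\qquad e_{\ga\delta}=e_\ga+e_\delta,\qquad e_{w\ga w^{-1}}=w\cdot e_\ga .
\end{equation}

\begin{defn}
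The {\bf bending Hamiltonian} of a meridian $\ga$ is the function $Q_\ga=\frac12\|e_\ga\|^2$ on $M$. We let $\cB$ be the real Lie algebra generated by these functions under the Poisson bracket.
\end{defn}

If $\ga$ is disjoint from the curves $a_i$, then $e_\ga$ is the sum of a subset of the edges of the polygon. For $K=SU(2)$ these $Q_\ga$ are, up to a factor, the functions studied in \cite{KM2}. We will also need meridians which cross the curves $a_i$.

\begin{lem}\label{band}
For every $n\in\Z$ the function $F_n=\langle b_2^nb_1\cdot p_1,\,p_1\rangle$ belongs to $\cB$.
\end{lem}
\proof Cut $\Sigma$ along $a_1$. The two boundary circles are represented by $a_1$ and $a_1^*=b_1a_1^{-1}b_1^{-1}$, and they bound a pair of pants together with the meridian $a_1a_1^*$. The loop $b_2$ lies in the cut surface. Push the circle $a_1^*$ around this loop $n$ times, and let $\ga$ be the image of the curve $a_1a_1^*$. Then $\ga$ is a band sum of the two circles, so it is a meridian. Up to conjugation it has the form $a_1\,v\,a_1^*v^{-1}$, where $v$ maps to $b_2^n$ in $F$. By (\ref{e}),
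$$
Q_\ga={\textstyle\frac12}\|p_1-b_2^nb_1\cdot p_1\|^2=2Q_{a_1}-F_n.
$$
\qed

\section{Linearization of the Dehn twists along meridians.}

Let $\cT\subset\Gamma$ be the group generated by the twists along meridians. Define $s_\eps:M\to M$ by $s_\eps(b,p)=(b,\eps p)$. This map multiplies the symplectic form by $\eps$. For $\phi\in\cT$ we put
$$
\phi_{[\eps]}=s_\eps^{-1}\circ\phi\circ s_\eps ,
$$
wherever this is defined. It is a symplectic map between open subsets of $M$, and the rescaling respects composition. We write $\Phi^H_t$ for the Hamiltonian flow of $H$. All limits of maps and functions below are in the $C^\infty$ topology on compact sets.

\begin{lem}\label{lin}
Let $\ga$ be a meridian. On any compact subset of $M$ and for small $\eps$, the map $(T_\ga)_{[\eps]}$ is the time $\eps$ map of a Hamiltonian of the form $Q_\ga+O(\eps)$.
\end{lem}
\proof Near $L$ define $f_\ga(\rho)=\frac12\|\log\rho(\ga)\|^2$. By \cite{Go2}, the flow of $f_\ga$ twists $\rho$ along $\ga$ by the element $\exp(t\log\rho(\ga))$. With the appropriate sign convention its time one map is therefore $T_\ga$. Hence $(T_\ga)_{[\eps]}$ is the time one map of $\eps^{-1}f_\ga\circ s_\eps$, which is the time $\eps$ map of $\eps^{-2}f_\ga\circ s_\eps$. Finally $\log\rho(\ga)=e_\ga+O(\|p\|^2)$ gives $\eps^{-2}f_\ga\circ s_\eps=Q_\ga+O(\eps)$. \qed

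In particular $\phi_{[\eps]}$ tends to the identity for each fixed $\phi\in\cT$.

\begin{prop}\label{word}
Let $\phi$ be a word in the twists $T_{\ga_i}^{\pm1}$ with exponent sums $n_i$, and put $Q=\sum n_iQ_{\ga_i}$. Let $t>0$ and $\eps=t/N$. Suppose that the flow of $Q$ exists up to time $t$ on a compact set $C\subset M$. Then
$$
(\phi^N)_{[\eps]}\longrightarrow\Phi^Q_t \quad\hbox{near $C$, as } N\to\infty .
$$
Moreover $(\phi^N)_{[\eps]}$ is the end of a Hamiltonian isotopy which passes through the maps $(\phi^j)_{[\eps]}$, $0\le j\le N$, and whose trajectories converge uniformly to those of $Q$.
\end{prop}
\proof By Lemma \ref{lin}, $\phi_{[\eps]}$ is a composition of a fixed number of Hamiltonian flows, each run for time $\pm\eps$. It differs from $\Phi^Q_\eps$ by $O(\eps^2)$ in every $C^k$ norm. The statement now follows from the convergence of Euler's method, applied to the flow and to its derivatives. \qed

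To pass from linear combinations to brackets we allow the mapping class to depend on $\eps$.

\begin{defn}
Let $\Lambda\subset\cT$ be a subgroup. A function $H$ on $M$ is {\bf $\Lambda$-realizable} if the following holds. Whenever the flow of $H$ exists up to time $t$ on a compact set $C$, there are elements $\phi_\eps\in\Lambda$, defined for all small $\eps>0$, such that $(\phi_\eps)_{[\eps]}\to\Phi^H_t$ near $C$ as $\eps\to0$.
\end{defn}

We write $\Lambda^{(k)}$ and $\cB^{(k)}$ for the terms of the derived series.

\begin{thm}\label{real}
Fix $N\ge1$ and let $\Lambda$ be generated by the $N$-th powers of the twists along meridians. Then every element of $\cB^{(k)}$ is $\Lambda^{(k)}$-realizable, for all $k\ge0$.
\end{thm}
\proof Each $Q_\ga$ is $\Lambda$-realizable: by Lemma \ref{lin} we may take $\phi_\eps=T_\ga^{n}$, where $n$ is a multiple of $N$ and $n\eps\to t$.

Now let $\Lambda'\subset\cT$ be any subgroup, and let $H,H'$ be $\Lambda'$-realizable. Clearly so are their real multiples. We use the product formulas
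$$
\Phi^{H+H'}_t=\lim_{n\to\infty}\big(\Phi^H_{t/n}\Phi^{H'}_{t/n}\big)^n,\qquad
\Phi^{\pm\{H,H'\}}_t=\lim_{n\to\infty}\big[\Phi^H_{\sqrt{t/n}},\Phi^{H'}_{\sqrt{t/n}}\big]^n\quad(t>0).
$$
They hold near any compact set on which the left side exists, and for large $n$ all the intermediate points stay in a fixed compact set. For fixed $n$, replace the two flows on the right by the corresponding rescaled elements of $\Lambda'$. The resulting product converges as $\eps\to0$ to the product of flows. Letting $n$ tend to infinity slowly with $1/\eps$, we see that $H+H'$ is $\Lambda'$-realizable and that $\{H,H'\}$ is $[\Lambda',\Lambda']$-realizable. This gives the case $k=0$, and the general case follows by induction. \qed

\section{Invariant tori for $SU(2)$.}

We will use the KAM theorem in the following form. See \cite{La} and \cite{Sh} for maps, and \cite{Po} for the corresponding theorem on flows.

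\begin{thm}\label{kam}
Let $B\subset\R^d$ be a closed ball and let $h$ be an analytic function near $B$ with nondegenerate Hessian. Put $\tau(\vartheta,I)=(\vartheta+\nabla h(I),I)$. There are an integer $l$ and a $C^l$-neighborhood ${\cal U}$ of $\tau$ with the following property. Every smooth exact symplectic embedding $\T^d\times B\to\T^d\times\R^d$ in ${\cal U}$ has a compact invariant set of positive measure which is a union of invariant Lagrangian tori. On each of these tori the map is conjugate to a translation.
\end{thm}

For the rest of this section $K=SU(2)$, so $d=3g-3$. Let $\ga_1,...,\ga_d$ be a pants decomposition by meridians. Put $J_i=\|e_{\ga_i}\|$ and
$$
Q_P=\sum_{i=1}^d Q_{\ga_i}=\frac12\sum_{i=1}^d J_i^2 .
$$

\begin{lem}\label{int}
Some open subset of $M$ has action-angle coordinates $(\vartheta,I)$ in which $Q_P$ is a quadratic polynomial in $I$ with nondegenerate Hessian.
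\end{lem}
\proof Let $\Delta\subset\R^d_{>0}$ be the open cone given by the strict triangle inequalities, three for each pair of pants. At a point of $\tilde M$ with $J\in\Delta$, each pair of pants determines a nondegenerate triangle in $\fk$. So the stabilizer of this point is $\pm1$.

The curves $\ga_i$ normally generate the kernel of $\pi\to F$. By (\ref{e}), $\|p\|$ is bounded by a multiple of $\max J_i$. Thus $J:J^{-1}(\Delta)\to\Delta$ is a proper map defined on an open subset of $M$.

This map is onto. Indeed, for $J^0\in\Delta$ and small $\eps$ there is a representation with $\|\log\rho(\ga_i)\|=\eps J^0_i$. It is obtained by gluing representations of the pairs of pants, see \cite{JW}. These representations are within $O(\eps)$ of $L$. Their images under $s_\eps^{-1}$ therefore accumulate at a point where $J=J^0$.

By \cite{Go2} the functions $\|\log\rho(\ga_i)\|$ Poisson commute, and their flows have a common period $t_0$. The same holds for the functions $\eps^{-1}\|\log\rho(\ga_i)\|\circ s_\eps$, and hence for their limits $J_i$.

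Choose a regular value of $J$ by Sard's theorem, and apply the Liouville--Arnold theorem to a component of its fiber. The period lattices of the nearby fibers vary continuously and contain $t_0\Z^d$, so they are constant. Hence the actions $I$ are obtained from $J$ by an invertible affine map. \qed

\noindent{\it Proof of Theorem A:} Choose concentric closed balls $B\subset B'$ of different radii in the range of the actions, and apply Theorem \ref{kam} to $h=Q_P$ on $B$. Put $Q=\sum n_iQ_{\ga_i}$. The function $Q/n-Q_P$ is a combination of $Q_{\ga_1},...,Q_{\ga_s}$ with coefficients at most $\eta$ in absolute value. So if $\eta$ is small enough, the trajectories of $Q/n$ starting in $\T^d\times B$ remain in the interior of $\T^d\times B'$ up to time one, and the time one map lies in ${\cal U}$. This choice of $\eta$ does not depend on $\phi$.

Let $N$ be large and put $\eps=1/(nN)$. By Proposition \ref{word}, $(\phi^N)_{[\eps]}$ belongs to ${\cal U}$. It is exact, since it is the end of a Hamiltonian isotopy inside $\T^d\times B'$. Theorem \ref{kam} gives a KAM set $Y$ of $\phi^N$ in $s_\eps(\T^d\times B)$. Then
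$$
Y\cup\phi(Y)\cup\dots\cup\phi^{N-1}(Y)
$$
is a KAM set of $\phi$. It lies in $s_\eps(\T^d\times B')$, which is within $O(\eps)$ of $L$. \qed

\noindent{\it Proof of the Corollary:} Some pseudo-Anosov map of $\Sigma$ extends over $V$, see \cite{FL}. The image $\ga$ of $\ga_1$ under a high power of it is a meridian, and $\ga_1\cup\ga$ fills $\Sigma$. Whenever $P\cup\ga$ fills, $T_P^nT_\ga^{-1}$ is pseudo-Anosov for all $n\ge1$ by Thurston's construction \cite{Th}. Theorem A applies as soon as $n\ge1/\eta$. This proves (i).

For (ii), give positive probability to each of $T_{\ga_1}^{\pm1},...,T_{\ga_d}^{\pm1},T_\ga^{\pm1}$. Choose the probabilities so that the mean exponent is the same positive number for all the $T_{\ga_i}$, and is zero for $T_\ga$. By the law of large numbers, Theorem A applies to the $n$-th step with probability tending to $1$. By \cite{Ma}, the $n$-th step is also pseudo-Anosov with probability tending to $1$. \qed

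\section{The eigenvalues of primitive elements.}

We return to an arbitrary $K$, of rank $r$. An element of $F$ is {\em primitive} if it belongs to a basis. We will show that the eigenvalues of primitive elements give local coordinates on $L^*$ at almost every point.

Let $T$ be a maximal torus with Lie algebra $\ft$. Put $\fg=\fk\otimes\C$ and $\fh=\ft\otimes\C$. We write $\fz(y)$ for the centralizer of $y$ in the Lie algebra, and call $y$ {\em regular} if $\dim\fz(y)=r$. Let $P_1,...,P_r$ be homogeneous generators of the invariant polynomials on $\fg$. We use three standard facts.

\begin{itemize}
\item The gradients $\nabla P_a(y)$ lie in $\fz(y)$, and they form a basis of it if $y$ is regular \cite{Ko}.
\item The non-regular elements have codimension $3$ in $\fg$, see \cite{Ve}.
\item The module of polynomial vector fields on $\fh$ which are tangent to all root hyperplanes is freely generated by the restrictions of the $\nabla P_a$. This is a theorem of Saito, see \cite[Theorem 6.60]{OT}.
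\end{itemize}

\begin{lem}\label{shift}
For generic $x\in\fk$, the spaces $\fz(x+h)$, where $h\in\ft$ and $x+h$ is regular, span a subspace of $\fk$ of codimension at most $r$.
\end{lem}
\proof For generic $x$ all the root components $x_\al$ are nonzero, and the complement of
$$
U=\{h\in\fh: x+h\hbox{ is regular}\}
$$
has codimension at least $3$ in $\fh$. Suppose that $\xi$ is orthogonal to all the spaces in the statement. It suffices to show that $\xi\in[\fh,x]$.

The polynomials $\langle\xi,\nabla P_a(x+h)\rangle$ vanish identically on $\fh$. So $\xi$ is a section over $U$ of the vector bundle $E$ with fiber $[\fg,x+h]$. There is an exact sequence of bundles on $U$
$$
0\to{\cal O}^r\to\fg\otimes{\cal O}\to E\to0 .
$$
By the bound on the codimension, $H^1(U,{\cal O})=0$ and regular functions on $U$ are polynomials. Hence there is a polynomial map $\zeta:\fh\to\fg$ with
$$
[\zeta(h),x+h]=\xi .
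$$
Choose $\zeta$ of least degree $m$, and let $\zeta_j$ be its homogeneous parts. In degree $m+1$ the equation reads $[\zeta_m(h),h]=0$. So $\zeta_m$ takes values in $\fh$.

Suppose that $m\ge1$. In degree $m$ the equation gives, for every root $\al$,
$$
\al(\zeta_m(h))\,x_\al=\al(h)\,\zeta_{m-1}(h)_\al .
$$
Thus $\zeta_m$ is tangent to all the root hyperplanes, and $\zeta_m=\sum q_a\nabla P_a$ with homogeneous polynomials $q_a$. But then $\zeta(h)-\sum q_a(h)\nabla P_a(x+h)$ is a solution of smaller degree. This contradiction shows that $\zeta$ is a constant in $\fh$, and $\xi=[\zeta,x]$. \qed

Let $\chi$ range over the real and imaginary parts of the characters of $K$. Define $\nabla\chi(b)\in\fk$ by $\langle\nabla\chi(b),y\rangle=\frac{d}{ds}\big|_{s=0}\chi(e^{sy}b)$. This vector is fixed by $b$.

\begin{lem}\label{coset}
For almost every $b\in K$, a vector which is orthogonal to $\nabla\chi(bt)$ for all $\chi$ and all $t\in T$ belongs to $(1-b)\cdot\ft$.
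\end{lem}
\proof The vectors $\nabla\chi(bt)$ are orthogonal to $(1-bt)\cdot\ft=(1-b)\cdot\ft$, which has dimension $r$ for almost every $b$. So it suffices to show that they span a subspace of codimension at most $r$. This says that one of a family of analytic functions of $b$ is nonzero. Since $K$ is connected, it is enough to check it for a single $b$.

By Lemma \ref{shift} there are $x\in\fk$ and finitely many $h_j\in\ft$ such that the $x+h_j$ are regular and $\sum_j\fz(x+h_j)$ has codimension at most $r$. Take $b=e^{\eps x}$ and $t_j=e^{\eps h_j}$. For small $\eps$ the vectors $\nabla\chi(bt_j)$ span $\fz(\eps^{-1}\log(bt_j))$, which tends to $\fz(x+h_j)$ as $\eps\to0$. \qed

Call $\si\in\Hom(F,K)$ {\em generic} if it has the following properties.

\begin{enumerate}
\item The centralizer of $\si$ is the center of $K$.
\item For each primitive $w$, the element $\si(w)$ generates a dense subgroup of a maximal torus.
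\item For $i\ne j$, Lemma \ref{coset} holds for $b=\si(b_i)$ and the torus containing $\si(b_j)$.
\item For distinct $i,j,l$, the Cartan subalgebras $\fz(b_i),\fz(b_j),\fz(b_l)$ are linearly independent.
\end{enumerate}

Almost every $\si$ is generic. The first property is standard. For the second, note that $\si(w)$ is Haar distributed. The third follows from Lemma \ref{coset} and Fubini's theorem. The fourth is a Zariski open condition, so it suffices to give one example in $\fg$. Let $e$ and $f$ be the sums of the simple root vectors and of the negative simple root vectors. Then $\fh$, $\exp({\rm ad}\,e)\fh$ and $\exp({\rm ad}\,f)\fh$ are independent, as one sees from the components of height $1$ and $-1$.

Let $\si$ be generic and $w$ primitive. By the second property, the eigenvalues of $\si(w)$ on the root spaces are distinct and different from $1$. We write them as $\exp(\sqrt{-1}\,\theta^w_\al)$. The $\theta^w_\al$ are analytic functions on $L^*$ near $\si$.

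\begin{prop}\label{coord}
If $\si$ is generic, the differentials $d\theta^w_\al$ span $T^*_\si L^*$.
\end{prop}
\proof Let $c\in Z^1(F,\fk)$ be a cocycle killed by all of them. The roots span $\ft^*$, so $c(w)$ is orthogonal to $\fz(w)$ for every primitive $w$. We must show that $c$ is a coboundary.

Fix $i\ne j$, and let $T$ be the torus containing $b_j$. After subtracting a coboundary we may assume that $c(b_j)=0$. The elements $b_ib_j^n$ are primitive, and $c(b_ib_j^n)=c(b_i)$. So $c(b_i)$ is orthogonal to $\nabla\chi(b_ib_j^n)$ for all $n$. By density it is orthogonal to $\nabla\chi(b_it)$ for all $t\in T$. Hence $c(b_i)=(1-b_i)\cdot h$ for some $h\in\ft$, and also $c(b_j)=0=(1-b_j)\cdot h$.

Thus on each subgroup $\langle b_i,b_j\rangle$ the original cocycle is the coboundary of a vector $v_{ij}=v_{ji}$. If $g=2$ we are done. Otherwise, for distinct $i,j,l$ we have
$$
v_{ij}-v_{il}\in\fz(b_i),\qquad v_{il}-v_{jl}\in\fz(b_l),\qquad v_{jl}-v_{ij}\in\fz(b_j).
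$$
These three vectors have sum zero, so they vanish by the fourth property. Hence all the $v_{ij}$ are equal. \qed

\section{The jets of the bending Hamiltonians.}

In this section we work on $T^*L^*\subset M$, where the elements of $\cB$ are analytic. For a point $m$ and $j\ge2$, let $\cB_j(m)\subset S^j(T^*_mM)$ be the space of homogeneous polynomials $P$ of degree $j$ for which some $H\in\cB$ has the Taylor expansion
$$
H=H(m)+P+O(j+1)
$$
at $m$. We define $\cB^{(k)}_j(m)$ in the same way. Taking leading terms of brackets gives
\begin{equation}\label{gr}
\{\cB_2(m),\cB_j(m)\}\subset\cB_j(m),\qquad
\{\cB^{(k)}_2(m),\cB^{(k)}_j(m)\}\subset\cB^{(k+1)}_j(m).
\end{equation}
The space $\cB_2(m)$ consists of the linearizations at $m$ of those fields of $\cB$ which vanish there.

\begin{defn}
A covector $\xi\in T_m^*M$ is {\bf admissible} if $\xi^2\in\cB_2(m)$ and $\xi^4\in\cB_4(m)$.
\end{defn}

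\begin{lem}\label{adm}
Let $\si$ be generic, let $w$ be primitive and let $\al$ be a root. There is a complex-valued analytic function $u$, defined over a neighborhood of $\si$ and not identically zero on the fiber $T^*_\si L^*$, such that $d\theta^w_\al$ is admissible at every point where $u\ne0$.
\end{lem}
\proof Every outer automorphism of $F$ is induced by a homeomorphism of $V$, see \cite{Gr}. The functions $Q_\ga=\frac12\|c(\ga)\|^2$ on $T^*L^*$ do not depend on the choice of generators. So we may choose the generators of \S2 in such a way that $w=b_2$. We drop the superscript $w$.

Near $\si$, let $\Pi_\beta$ be the projection to the $\beta$-root space of $b_2$, and let $\Pi_0$ be the projection to $\ft=\fz(b_2)$. Put $u_\beta=\langle\Pi_\beta(b_1\cdot p_1),p_1\rangle$. The functions of Lemma \ref{band} are
$$
F_n=u_0+\sum_\beta e^{\sqrt{-1}\,n\theta_\beta}\,u_\beta,\qquad u_{-\beta}=\overline{u_\beta}.
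$$
Therefore, for every real polynomial $f$, the algebra $\cB$ contains a function which over a neighborhood of $\si$ equals
$$
H_f=f(1)\,u_0+\sum_\beta f(e^{\sqrt{-1}\,\theta_\beta})\,u_\beta .
$$

We take $u=u_\al$. Let $m$ be a point with $u(m)\ne0$, and let $j=2$ or $4$. The numbers $1$ and $e^{\sqrt{-1}\,\theta_\beta(m)}$ are distinct. By Hermite interpolation there is a real polynomial $f$ with $f(1)=0$, which vanishes to order $j+1$ at $e^{\sqrt{-1}\,\theta_\beta(m)}$ for all $\beta\ne\pm\al$, and which satisfies
$$
f(e^{\sqrt{-1}\,\theta})=\frac{(\theta-\theta_\al(m))^j}{2u(m)}+O\big((\theta-\theta_\al(m))^{j+1}\big).
$$
Then $H_f=(\theta_\al-\theta_\al(m))^j+O(j+1)$ at $m$. So $d\theta_\al$ is admissible at $m$.

It remains to see that $u$ is nonzero on the fiber. The root spaces are lines, so $u$ is the product of a root component of $b_1\cdot p_1$ and a root component of $p_1$. We show that no such component vanishes identically. The image of $1-b_2$ is $\ft^\perp$. Hence on the fiber $p_1$ takes every value in
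$$
A=\{p:\ (1-b_1)\cdot p\perp\ft\}.
$$
The orthogonal complements of $A$ and of $b_1\cdot A$ are $(1-b_1^{-1})\cdot\ft$ and $(1-b_1)\cdot\ft$. For $b\in K$ and $h\in\ft$ we have
$$
\langle h-b\cdot h,\,h\rangle={\textstyle\frac12}\|h-b\cdot h\|^2 .
$$
So neither complement contains a nonzero vector of $\ft^\perp$. In particular neither contains a real root plane. \qed

\begin{lem}\label{flow}
Let $G\in\cB$ and suppose that the trajectory of $m$ stays in $T^*L^*$ up to time $t$. Then the pull-back by $\Phi^G_t$ of an admissible covector at $\Phi^G_t(m)$ is admissible at $m$.
\end{lem}
\proof Let $H\in\cB$. The $4$-jet of $H\circ\Phi^G_s$ at $m$ is an analytic function of $s$. Its derivatives at $s=0$ are the jets of the iterated brackets of $H$ with $G$. They lie in the finite dimensional space of $4$-jets of elements of $\cB$ at $m$. So the jet of $H\circ\Phi^G_t$ lies in this space too. \qed

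\begin{lem}\label{basis}
There is a point $m\in T^*L^*$ at which $T^*_mM$ has a basis of admissible covectors.
\end{lem}
\proof Let $\si$ be generic. By Proposition \ref{coord} we can choose local coordinates $x_1,...,x_d$ at $\si$ among the functions $\theta^w_\al$. By Lemma \ref{adm} there is a point $m$ over $\si$ such that the $dx_i$ are admissible at all points near $m$.

The function $G=\sum_{i=1}^g Q_{a_i}=\frac12\sum\|p_i\|^2$ is a positive definite quadratic form on each fiber. Hence the functions $x_i$ and $\{x_i,G\}$ are local coordinates at $m$. For small $t$ the covectors
$$
d(x_i\circ\Phi^G_t)=dx_i\pm t\,d\{x_i,G\}+O(t^2)
$$
are admissible at $m$, by Lemma \ref{flow}. For small $t\ne0$ they form a basis together with the $dx_i$. \qed

\begin{thm}\label{jet}
There are a point $m\in M$ and Darboux coordinates $(y_1,z_1,...,y_d,z_d)$ centered at $m$ with the following property. For every $k\ge0$ some $H\in\cB^{(k)}$ has the expansion
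$$
H=H(m)+\frac12\sum_{i=1}^d I_i^2+O(5),\qquad I_i=\frac12(y_i^2+z_i^2).
$$
\end{thm}
\proof Take the point and the basis of Lemma \ref{basis}. Join two basis vectors $\xi,\xi'$ by an edge if their Poisson bracket $\{\xi,\xi'\}$ is nonzero. The components of this graph span subspaces $W_1,...,W_s$ of $T^*_mM$. They are orthogonal for the bracket, and hence symplectic.

We claim that $S^2W_i\subset\cB_2(m)$. We use (\ref{gr}) throughout. If $\xi,\xi'$ are adjacent, then
$$
\{\xi^2,\xi'^2\}=4\{\xi,\xi'\}\,\xi\xi'
$$
shows that $\xi\xi'\in\cB_2(m)$. Next suppose that $\xi\xi'\in\cB_2(m)$ and that $\xi''$ is adjacent to $\xi'$. Then
$$
\{\xi\xi',\xi''^2\}=2\{\xi',\xi''\}\,\xi\xi''+2\{\xi,\xi''\}\,\xi'\xi''
$$
shows that $\xi\xi''\in\cB_2(m)$. The claim follows by induction along paths in the graph.

Now $S^2W_i$ is the symplectic Lie algebra of $W_i$, and $S^4W_i$ is a nontrivial irreducible module over it. The submodule $S^4W_i\cap\cB_4(m)$ contains the fourth power of a basis vector. So $S^4W_i\subset\cB_4(m)$. Moreover $\{S^2W_i,S^jW_i\}=S^jW_i$ for $j=2,4$. By (\ref{gr}) and induction, $S^jW_i\subset\cB^{(k)}_j(m)$ for all $k$.

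Choose Darboux coordinates whose differentials at $m$ form a union of symplectic bases of the $W_i$. Then $\sum I_i^2$ lies in $\bigoplus S^4W_i$, hence in $\cB_4^{(k)}(m)$. \qed

\section{Pseudo-Anosov maps with invariant tori.}

We must still arrange that the mapping classes given by Theorem \ref{real} are pseudo-Anosov. For this we use a well-known analogue of a lemma of Abels, Margulis and Soifer \cite{AMS}. We include its proof.

\begin{lem}\label{ams}
Let $\Lambda$ be as in Theorem \ref{real} and let $k\ge0$. There is a finite set $S\subset\Lambda^{(k)}$ such that for every $\phi\in\Gamma$ one of the elements $\phi s$, $s\in S$, is pseudo-Anosov.
\end{lem}
\proof We saw in \S4 that there are two meridians which fill $\Sigma$. By \cite{Th}, the group generated by the $N$-th powers of their twists maps onto a non-elementary Fuchsian group, and the elements with hyperbolic image are pseudo-Anosov. The derived subgroups of this Fuchsian group are again non-elementary. So $\Lambda^{(k)}$ contains three pairwise independent pseudo-Anosov maps.

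By \cite{MM} the curve graph is $\delta$-hyperbolic, and the pseudo-Anosov maps are exactly the elements which act loxodromically. Fix a vertex $o$ and write $(\cdot|\cdot)$ for the Gromov product at $o$. Taking high powers of the three maps, we find a constant $C$ and elements $s_1,s_2,s_3\in\Lambda^{(k)}$ with
$$
(s_io|s_jo)\le C,\quad (s_i^{-1}o|s_j^{-1}o)\le C\quad(i\ne j),\qquad d(o,s_io)\ge R,
$$
where $R=2C+4\delta+1$.

Suppose first that $d(o,\phi o)\ge R$. By hyperbolicity, $(\phi^{-1}o|s_io)$ exceeds $C+\delta$ for at most one $i$. The same is true of $(\phi o|s_i^{-1}o)$. Let $s$ be one of the $s_i$ for which neither happens. In the sequence
$$
o,\ \phi o,\ \phi so,\ \phi s\phi o,\ \phi s\phi so,\ \dots
$$
consecutive points are at distance at least $R$. At each point the Gromov product of its two neighbors is at most $C+\delta$. The distance from $o$ grows linearly along such a sequence, see \cite[Chapter 5]{GH}. Hence $\phi s$ is loxodromic.

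Finally choose $t\in\Lambda^{(k)}$ with $d(o,to)\ge2R$. If $d(o,\phi o)<R$ then $d(o,\phi to)\ge R$. So we may take $S=\{s_i,\,ts_i: i=1,2,3\}$. \qed

\noindent{\it Proof of Theorem B:} Let $N$ be the index of the normal core of $\Gamma'$, and let $\Lambda$ be as in Theorem \ref{real}. Then $\Lambda\subset\Gamma'$. Meridians have algebraic intersection number zero, so their twists commute on $H_1(\Sigma)$. Thus $\Lambda^{(1)}\subset\cI(1)$. Since $[\cI(i),\cI(j)]\subset\cI(i+j)$, we obtain
$$
\Lambda^{(k)}\subset\Gamma'\cap\cI(k).
$$

Let $m$, the Darboux coordinates and $H\in\cB^{(k)}$ be as in Theorem \ref{jet}. Put $h=\frac12\sum I_i^2$. Fix a closed ball $B\subset\R^d_{>0}$. In symplectic polar coordinates, $\T^d\times B$ is a subset of the interior of a round closed ball $D\subset\R^{2d}$ centered at the origin. The flow of $h$ preserves $D$, and its time one map is $(\vartheta,I)\mapsto(\vartheta+I,I)$. Let ${\cal U}$ be the neighborhood of this map given by Theorem \ref{kam}.

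Dilate the Darboux coordinates by a factor $\lambda^{-1}$, where $\lambda$ is small. In the new coordinates $\Phi^H_{\lambda^{-2}}$ is the time one map of
$$
\lambda^{-4}\big(H(\lambda y,\lambda z)-H(m)\big)=h+O(\lambda).
$$
Fix $\lambda$ so small that this map is defined near $D$ and that its restriction to $\T^d\times B$ lies in ${\cal U}$.

By Theorem \ref{real} there are $\phi_\eps\in\Lambda^{(k)}$ such that $(\phi_\eps)_{[\eps]}\to\Phi^H_{\lambda^{-2}}$ near $D$. By Lemma \ref{ams} there are $s(\eps)\in S$ such that $\psi_\eps=\phi_\eps\, s(\eps)$ is pseudo-Anosov. The set $S$ is finite, so $s(\eps)_{[\eps]}$ tends to the identity. Hence $(\psi_\eps)_{[\eps]}$ also converges to $\Phi^H_{\lambda^{-2}}$ near $D$.

For small $\eps$ the restriction of $(\psi_\eps)_{[\eps]}$ to $\T^d\times B$ therefore lies in ${\cal U}$. It is exact, because $(\psi_\eps)_{[\eps]}$ is symplectic on the whole ball $D$. By Theorem \ref{kam}, the pseudo-Anosov map $\psi_\eps\in\Gamma'\cap\cI(k)$ has a KAM set in $s_\eps(D)$. For small $\eps$ this set is contained in $O$ and its complement has positive measure. This proves Theorem B. \qed

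\begin{thebibliography}{FGLM}

\bibitem[AMS]{AMS} H.~Abels, G.~Margulis and G.~Soifer, {\em Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995), 1--30.

\bibitem[Bo]{Bo} Y.~Bouilly, {\em On the Torelli groups action on compact character varieties}, preprint, 2020.

\bibitem[Br]{Br} R.~Brown, {\em Anosov mapping class actions on the $SU(2)$-representation variety of a punctured torus}, Ergodic Theory Dynam. Systems 18 (1998), 539--554.

\bibitem[CMS]{CMS} D.~Chasteen-Boyd, S.~Maloni and S.~Schlich, {\em Dynamics and geometry of character varieties for surface groups}, arXiv:2607.06473.

\bibitem[FL]{FL} A.~Fathi and F.~Laudenbach, {\em Diff\'eomorphismes pseudo-Anosov et d\'ecomposition de Heegaard}, C. R. Acad. Sci. Paris 291 (1980), 423--425.

\bibitem[FGLM]{FGLM} G.~Forni, W.~Goldman, S.~Lawton and C.~Matheus, {\em Non-ergodicity on $SU(2)$ and $SU(3)$ character varieties of the once-punctured torus}, arXiv:2206.14183.

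\bibitem[FM]{FM} L.~Funar and J.~March\'e, {\em The first Johnson subgroups act ergodically on $SU_2$-character varieties}, J. Differential Geom. 95 (2013), 407--418.

\bibitem[Gh]{Gh} \'E.~Ghys, {\em Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993), 137--178.

\bibitem[GH]{GH} \'E.~Ghys and P.~de la Harpe (eds.), {\em Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem[Go1]{Go1} W.~Goldman, {\em The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984), 200--225.

\bibitem[Go2]{Go2} W.~Goldman, {\em Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986), 263--302.

\bibitem[Go3]{Go3} W.~Goldman, {\em Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997), 475--507.

\bibitem[Go4]{Go4} W.~Goldman, {\em Mapping class group dynamics on surface group representations}, in Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74 (2006), 189--214.

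\bibitem[Gr]{Gr} H.~B.~Griffiths, {\em Automorphisms of a 3-dimensional handlebody}, Abh. Math. Sem. Univ. Hamburg 26 (1964), 191--210.

\bibitem[Hu]{Hu} J.~Huebschmann, {\em Symplectic and Poisson structures of certain moduli spaces I}, Duke Math. J. 80 (1995), 737--756.

\bibitem[Je]{Je} L.~Jeffrey, {\em Extended moduli spaces of flat connections on Riemann surfaces}, Math. Ann. 298 (1994), 667--692.

\bibitem[JW]{JW} L.~Jeffrey and J.~Weitsman, {\em Bohr--Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula}, Comm. Math. Phys. 150 (1992), 593--630.

\bibitem[KM1]{KM1} M.~Kapovich and J.~Millson, {\em The symplectic geometry of polygons in Euclidean space}, J. Differential Geom. 44 (1996), 479--513.

\bibitem[KM2]{KM2} M.~Kapovich and J.~Millson, {\em Quantization of bending deformations of polygons in ${\mathbb E}^3$, hypergeometric integrals and the Gassner representation}, Canad. Math. Bull. 44 (2001), 36--60.

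\bibitem[Kl]{Kl} A.~Klyachko, {\em Spatial polygons and stable configurations of points in the projective line}, in Algebraic geometry and its applications, Vieweg, 1994, 67--84.

\bibitem[Ko]{Ko} B.~Kostant, {\em Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963), 327--404.

\bibitem[La]{La} V.~Lazutkin, {\em KAM theory and semiclassical approximations to eigenfunctions}, Springer, 1993.

\bibitem[LR]{LR} F.~Loray and J.~Rebelo, {\em Minimal, rigid foliations by curves on $\C{\mathbb P}^n$}, J. Eur. Math. Soc. 5 (2003), 147--201.

\bibitem[Ma]{Ma} J.~Maher, {\em Random walks on the mapping class group}, Duke Math. J. 156 (2011), 429--468.

\bibitem[MM]{MM} H.~Masur and Y.~Minsky, {\em Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[OT]{OT} P.~Orlik and H.~Terao, {\em Arrangements of hyperplanes}, Springer, 1992.

\bibitem[PX]{PX} D.~Pickrell and E.~Xia, {\em Ergodicity of mapping class group actions on representation varieties, I. Closed surfaces}, Comment. Math. Helv. 77 (2002), 339--362.

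\bibitem[Po]{Po} J.~P\"oschel, {\em Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem[Sa]{Sa} F.~Saadi, {\em Non-ergodicity on the $SU(2)$-character varieties}, preprint, 2024.

\bibitem[Sh]{Sh} Z.~Shang, {\em A note on the KAM theorem for symplectic mappings}, J. Dynam. Differential Equations 12 (2000), 357--383.

\bibitem[SS]{SS} I.~Singer and S.~Sternberg, {\em The infinite groups of Lie and Cartan I}, J. Analyse Math. 15 (1965), 1--114.

\bibitem[Th]{Th} W.~Thurston, {\em On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

\bibitem[Ve]{Ve} F.~Veldkamp, {\em The center of the universal enveloping algebra of a Lie algebra in characteristic $p$}, Ann. Sci. \'Ecole Norm. Sup. 5 (1972), 217--240.

\end{thebibliography}
\end{document}
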